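\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\def\M{{\cal M}}
\def\A{{\cal A}}
\def\T{{\cal T}}
\def\K{{\cal K}}
\def\D{{\cal D}}
\def\Sieg{\mathfrak{H}}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\Q{\mathbb{Q}}
\def\C{\mathbb{C}}
\def\p{\partial}
\def\e{\varepsilon}
\def\Sp{{\rm Sp}}
\def\Mod{{\rm Mod}}
\def\Lev{{\rm Lev}}
\def\ind{{\rm ind}}
\def\endpf{\hfill$\square$}

\begin{document}
\title{A Lefschetz theorem for arbitrary divisors\\ on the moduli space of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a Lefschetz hyperplane theorem on the moduli spaces of curves and of Abelian varieties that needs no genericity assumption. The common zero set of any $c$ modular forms of positive weight on the Teichm\"uller space of genus $g$ is $(g-3-c)$-connected, and this range is optimal for all $g\geq 3$ and $c\leq g-2$. In particular, for $g\geq 5$ the orbifold fundamental group of every divisor in $\M_g$ is the mapping class group. On the Siegel space the corresponding range is $g(g-1)/2-1-c$. The proof uses Morse functions built from the energies of holomorphic differentials with prescribed imaginary periods.
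\end{abstract}

\section{Introduction.}

Krichever and Zakharov \cite{KZ} extended the integrals of soliton equations to functions on moduli spaces of curves, and described their critical points by means of real-normalized differentials. The aim behind their work was to understand the moduli space $\M_g$ through Morse theory. Real-normalized differentials are known to limit how far $\M_g$ can resemble a projective variety. For instance, they give a proof \cite{GK} of the theorem of Diaz \cite{Diaz} that a compact subvariety of $\M_g$ has dimension at most $g-2$. In this paper we prove a result in the opposite direction. As far as the Lefschetz hyperplane theorem is concerned, $\M_g$ behaves like a projective manifold of dimension $g-2$.

The Lefschetz theorem says that if $Z$ is any ample divisor in a projective manifold $Y$ of dimension $n$, then the pair $(Y,Z)$ is $(n-1)$-connected. For quasi-projective $Y$, the theorem of Goresky and MacPherson \cite[Part II, 1.2]{GM} gives the same conclusion if $Z$ is a {\it generic} hyperplane section, or if $Z$ is replaced by a neighborhood of the hyperplane. Every divisor in $\M_g$ is ample for $g\geq3$. However, divisors defined by geometric conditions on a curve are typically far from generic, since their closures contain the boundary of the Satake compactification.

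Genus three shows that the difference matters. The preimage of a generic hyperplane section of $\M_3$ in the Teichm\"uller space $\T_3$ is $4$-connected. The preimage of the hyperelliptic divisor has infinitely many components. We determine exactly how much connectivity can be lost in this way.

Our main results are Theorems \ref{main2} and \ref{main3}. The second of them implies the following. Let $f_1,\ldots,f_c$ be modular forms of positive weight on $\T_g$ for a subgroup of finite index in the mapping class group $\Mod_g$. Then
\begin{equation}\label{intro1}
\{f_1=\cdots=f_c=0\}\subset\T_g\quad\mbox{is $(g-3-c)$-connected.}
\end{equation}
Nothing is assumed about the singularities of the zero set, its dimension, or its behavior at infinity. For every $g\geq3$ and $1\leq c\leq g-2$, products of theta constants show that the range (\ref{intro1}) cannot be improved. For an arbitrary divisor $D\subset\M_g$ we obtain
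\begin{equation}\label{intro2}
\pi_1^{\rm orb}(D)\cong\Mod_g\quad (g\geq5),\qquad\quad H^i(D,\Q)\cong H^i(\M_g,\Q)\quad (i\leq g-4).
\end{equation}
We also prove a counterpart of the Diaz bound (Theorem \ref{sub}): a closed subvariety of $\M_g$ of dimension at least $2g$ meets every divisor and is never affine. The hyperelliptic locus, of dimension $2g-1$, shows that this is sharp. On the Siegel space $\Sieg_g$, Theorem \ref{main2} gives (\ref{intro1}) with $g(g-1)/2-1-c$ in place of $g-3-c$. For example, the closure of the Jacobian locus in $\Sieg_4$ is $4$-connected.

The closest earlier results known to us are the following. Hain \cite{Hain} proved that the monodromy of a smooth variety dominating a divisor in $\M_g$ has open closure in $\Sp(2g,\widehat\Z)$; see \cite{LW} for positive characteristic. Our theorem is complementary to his. It concerns the whole mapping class group and the higher homotopy groups, but it applies to the divisor itself, and we prove nothing about the normalization of a divisor that crosses itself. Mondello and Salvati Manni \cite{MS} studied when a complete intersection of small codimension in a Siegel modular variety has irreducible preimage in $\Sieg_g$. Kordek \cite{Kordek} found the homotopy type of the zero set of a theta function of genus two. Note that (\ref{intro1}) cannot be obtained by restricting to compact subvarieties. It is not known whether $\M_4$ contains a compact surface, and a compact subvariety through a very general point of $\A_g$ has dimension at most $g-1$ \cite{GMST}.

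We follow the Morse-theoretic proof of the Lefschetz theorem due to Andreotti--Frankel \cite{AF}, Bott \cite{Bott} and, for vector bundles, Griffiths \cite{Griffiths}. To the squared norm of the defining section we add a barrier that keeps the gradient flow away from infinity. The barrier is made of plurisuperharmonic functions, and each function that is active at a critical point lowers the bound on the index by one. The main step is to arrange that at most $2g-1$ of them are active at any point, although a curve can acquire $3g-3$ nodes. These functions are not the soliton integrals of \cite{KZ}. They are made from Gram determinants of the holomorphic differentials with prescribed imaginary periods that are used in the proofs there. The pseudoconcavity of modular varieties goes back to Andreotti--Grauert \cite{AG} and Borel \cite{Borel}, and our argument at the cusps adapts the canonical filtration of Stuhler \cite{Stuhler} and Grayson \cite{Grayson}. Exhaustion functions with the opposite convexity were used by Mondello \cite{Mondello} to bound the cohomological dimension of $\M_g$.

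\section{The case of Abelian varieties}

We begin with manifolds that are proper over the moduli space $\A_g=\Sp(2g,\Z)\backslash\Sieg_g$ of principally polarized Abelian varieties. They have only one kind of degeneration, and all of the Morse theory is already present in this case. We write $\Lev\,u$ for the Levi form of a real function $u$, so that $\Lev\,u(v)=\sum u_{j\bar k}v_j\bar v_k$.

{\noindent\bf Definition.} A pair of spaces $(Y,Z)$ is {\it $m$-connected} if for $0\leq k\leq m$ every map $(D^k,S^{k-1})\to(Y,Z)$ is homotopic, relative to $S^{k-1}$, to a map into $Z$. A space is $(-1)$-connected if it is non-empty.

If $(Y,Z)$ is $m$-connected and $\widetilde Z$ is the preimage of $Z$ in a covering space $\widetilde Y$ of $Y$, then $(\widetilde Y,\widetilde Z)$ is $m$-connected, by lifting homotopies. If in addition $\widetilde Y$ is contractible, then $\widetilde Z$ is $(m-1)$-connected.

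{\noindent\bf Definition.} A holomorphic vector bundle $E$ is {\it positive} if it has a Hermitian metric whose curvature $\Theta$ satisfies $(\Theta(v,\bar v)e,e)>0$ for all non-zero tangent vectors $v$ and non-zero $e\in E$.

A direct sum of positive line bundles is positive. We impose no growth conditions on the metric.

Let $Y$ be a connected complex manifold carrying a holomorphic family of principally polarized Abelian varieties of dimension $g$. Its {\it period map} $\phi:Y\to\A_g$ lifts locally to a holomorphic map to $\Sieg_g$.

\begin{theo}\label{main2}
Suppose that $\dim Y=n$ and that the period map $\phi:Y\to\A_g$ is proper. Let $Z$ be the zero set of any holomorphic section of a positive vector bundle of rank $c\geq1$ on $Y$. Then the pair $(Y,Z)$ is $(n-g-c)$-connected.
\end{theo}

{\bf Remark.} The loss of $g$ cannot be reduced. A product of $g$ affine modular curves of level $3$ is proper over $\A_g$. The trivial line bundle on it is positive, and the section $1$ has no zeros.

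{\bf Example: modular forms and theta functions.} Let $f_1,\ldots,f_c$ be Siegel modular forms of positive weight for a subgroup $G$ of finite index in $\Sp(2g,\Z)$. We may assume that $G$ lies in the subgroup of level $3$, and we take $Y=G\backslash\Sieg_g$. A form of weight $k>0$ is a section of a line bundle with the positive metric $(\det{\rm Im}\,\tau)^k|f|^2$. Since $\Sieg_g$ is contractible of dimension $g(g+1)/2$, we find that
\begin{equation}\label{siegel}
\{f_1=\cdots=f_c=0\}\subset\Sieg_g\quad\mbox{is $\Big(\frac{g(g-1)}2-1-c\Big)$-connected.}
\end{equation}
The closure of the Jacobian locus in $\Sieg_4$ is the zero set of the Schottky form \cite{Igusa}, so it is $4$-connected.

Next let $Y$ be the universal Abelian variety with a suitable level structure. A power of the Riemann theta function is a section of a line bundle on $Y$. This bundle is positive, because $2\pi y^t({\rm Im}\,\tau)^{-1}y-\frac12\log\det{\rm Im}\,\tau$ is a strictly convex function of ${\rm Im}\,\tau$ and $y={\rm Im}\,z$. Hence the zero set of $\theta(\tau,z)$ in $\Sieg_g\times\C^g$ is $(g(g+1)/2-2)$-connected. For $g=2$ it is an infinite wedge of $2$-spheres up to homotopy \cite{Kordek}, so the bound is attained.

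\bigskip

The proof of the theorem rests on the following property.

{\noindent\bf Definition.} A complex manifold $Y$ is {\it concave with defect $r$} if for every compact set $C\subset Y$ there are an open set $\Omega\supset C$ and a smooth proper function $p:\Omega\to[0,\infty)$ that vanishes on $C$ and satisfies the following condition. At each $x\in\Omega$ there is a complex subspace $V_x\subset T_xY$ of codimension at most $r$ such that
\begin{equation}\label{concave}
\p p(v)=0,\qquad \Lev\,p(v)\leq0\qquad\mbox{for all }v\in V_x.
\end{equation}

\begin{prop}\label{morse}
Let $Y$ be an $n$-dimensional complex manifold that is concave with defect $r$. Let $Z$ be the zero set of a holomorphic section $s$ of a positive vector bundle $E$ of rank $c\geq1$. Then $(Y,Z)$ is $(n-r-c)$-connected.
\end{prop}

{\bf Proof.} Let $f:(D^k,S^{k-1})\to(Y,Z)$ be a map with $k\leq n-r-c$. Choose $\Omega$ and $p$ for the compact set $C=f(D^k)$. The critical values of the proper function $p$ form a closed set of measure zero. Hence some interval $[t_0,t_1]$ with $0<t_0<t_1$ contains none of them. Let $\chi:[0,t_1)\to[0,\infty)$ be a smooth function that vanishes on $[0,t_0]$, has positive derivative on $(t_0,t_1)$, and tends to infinity at $t_1$. On the set $\{p<t_1\}$ consider
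\begin{equation}\label{h}
h=\|s\|^2+\chi(p).
\end{equation}
This function is proper and non-negative, and $h^{-1}(0)=Z\cap\{p\leq t_0\}$.

Let $x$ be a critical point with $h(x)>0$. We claim that $s(x)\neq0$. Otherwise $t_0<p(x)<t_1$ and $dh=\chi'(p)\,dp\neq0$ at $x$, a contradiction.

Let $\nabla$ be the Chern connection of $E$. For $v\in V_x$ we have $\p h(v)=0$ and $\p p(v)=0$, so $(\nabla_vs,s)=0$. Thus the complex linear map $v\mapsto\nabla_vs$ sends $V_x$ into the orthogonal complement of $s(x)$, which has dimension $c-1$. Its kernel $N$ has complex dimension
\[
\nu\geq n-r-c+1.
\]
For non-zero $v\in N$, the conditions (\ref{concave}) and the positivity of $E$ give
\[
\Lev\,h(v)=\|\nabla_vs\|^2-(\Theta(v,\bar v)s,s)+\chi'(p)\,\Lev\,p(v)+\chi''(p)\,|\p p(v)|^2<0.
\]
The real Hessian $H$ of $h$ at $x$ therefore satisfies $H(v)+H(iv)<0$ for all such $v$. If $H$ were non-negative on a real subspace $P\subset N$ of dimension greater than $\nu$, a non-zero vector of $P\cap iP$ would violate this inequality. Hence $H$ has at least $n-r-c+1$ negative eigenvalues.

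The pair $(Y,Z)$ can be triangulated \cite{Loj}, so $Z$ is a strong deformation retract of an open neighborhood $U$. The compact sets $\{h\leq a\}$ decrease to a subset of $Z$ as $a\to0$. Choose regular values $0<a<b$ of $h$ such that
\[
\{h\leq a\}\subset U,\qquad C\subset\{h<b\}.
\]
A $C^2$-small perturbation of $h$, supported in $h^{-1}(a,b)$, makes the critical points there non-degenerate and preserves the lower bound on their indices. By Morse theory, $\{h\leq b\}$ is obtained up to homotopy from $\{h\leq a\}$ by attaching cells of dimension at least $n-r-c+1>k$. Since $h$ vanishes on $f(S^{k-1})$, the map $f$ can be deformed relative to $S^{k-1}$ into $\{h\leq a\}$, and then inside $U$ into $Z$. \endpf

\bigskip

We now construct the function $p$. Let $L=\Z^{2g}$ with its unimodular symplectic form $\langle\ ,\ \rangle$. A point $\tau\in\Sieg_g$ determines a complex structure $J_\tau$ on $L\otimes\R$ and a Euclidean metric $(x,y)_\tau=\langle x,J_\tau y\rangle$. In this metric
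\begin{equation}\label{cs}
|\langle x,y\rangle|\leq\|x\|_\tau\|y\|_\tau.
\end{equation}
For a primitive sublattice $\Lambda\subset L$ with basis $x_1,\ldots,x_k$, define its covolume by
\[
d_\Lambda(\tau)=\|x_1\wedge\cdots\wedge x_k\|_\tau=\big(\det\,(x_i,x_j)_\tau\big)^{1/2},\qquad d_0=1.
\]

{\bf Remark.} For the Jacobian of a curve $\Gamma$ we can take $L=H^1(\Gamma,\Z)$. Each $x\in L$ is the class of ${\rm Im}\,\omega_x$ for a unique holomorphic differential $\omega_x$, and $\|x\|^2=\frac i2\int_\Gamma\omega_x\wedge\bar\omega_x$. For a standard basis of $L$, the $\omega_x$ are the differentials denoted $\Omega^h_{A_i},\Omega^h_{B_i}$ in \cite{KZ}.

\begin{prop}\label{covol}
The covolumes have the following properties.

\noindent{\bf A.} Each function $\log d_\Lambda$ is smooth and plurisubharmonic on $\Sieg_g$.

\noindent{\bf B.} Given a compact subset of $\Sieg_g$ and a constant $R$, only finitely many $\Lambda$ satisfy $d_\Lambda\leq R$ at some point of this subset.

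\noindent{\bf C.} If $\Lambda\vee\Lambda'$ denotes the smallest primitive sublattice containing $\Lambda$ and $\Lambda'$, then
\begin{equation}\label{submod}
d_{\Lambda\cap\Lambda'}\,d_{\Lambda\vee\Lambda'}\leq d_\Lambda\,d_{\Lambda'}.
\end{equation}
\end{prop}

{\bf Proof.} A geodesic through $\tau$ has the form $e^{tX}\tau$, where $X\in\mathfrak{sp}(2g,\R)$ is self-adjoint for $(\ ,\ )_\tau$. Put $\xi=x_1\wedge\cdots\wedge x_k$, and decompose it into orthogonal eigenvectors $\xi_j$ of $X$ with eigenvalues $a_j$. Then
\[
d_\Lambda(e^{tX}\tau)^2=\|e^{-tX}\xi\|^2_\tau=\sum_je^{-2a_jt}\|\xi_j\|_\tau^2,
\]
and the logarithm of this sum is convex in $t$. On a K\"ahler manifold the Levi form at $v$ is a positive multiple of the sum of the values of the Riemannian Hessian at $v$ and $iv$. This proves A.

The integral vector $\xi\in\bigwedge^kL$ determines $\Lambda$, and the metrics are uniformly equivalent over a compact set. This proves B.

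For C, realize quotient lattices by orthogonal projection. The isomorphism of $\Lambda/(\Lambda\cap\Lambda')$ onto $(\Lambda+\Lambda')/\Lambda'$ is then an orthogonal projection, so it does not increase the covolume. Replacing $\Lambda+\Lambda'$ by $\Lambda\vee\Lambda'$ does not increase it either. \endpf

We use two standard facts from the geometry of numbers. By Minkowski's second theorem, there is a constant $\kappa\geq1$, depending only on $g$, such that the successive minima $\mu_1\leq\cdots\leq\mu_k$ of any $\Lambda$ of rank $k$ satisfy
\begin{equation}\label{mink}
\mu_1\cdots\mu_k\leq\kappa\,d_\Lambda.
\end{equation}
By Mahler's criterion, a subset of $\A_g$ is relatively compact if and only if the norms of the non-zero vectors of $L$ have a positive lower bound on it.

Fix a number $T>2g+\log\kappa$. For each primitive {\it isotropic} sublattice $\Lambda$, of rank $k\leq g$, set
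\begin{equation}\label{uLambda}
u_\Lambda=-\log d_\Lambda-(Tk-k^2).
\end{equation}
In particular $u_0=0$. We have $\Lev\,u_\Lambda\leq0$, and the group $\Sp(2g,\Z)$ permutes these functions. Let
\[
\K=\{\tau\in\Sieg_g:\ u_\Lambda(\tau)\leq1\mbox{ for all isotropic }\Lambda\}.
\]
Every lattice of rank one is isotropic, so all non-zero vectors of $L$ have norm at least $e^{-T}$ on $\K$. Hence the closed invariant set $\K$ has compact image in $\A_g$.

\begin{prop}\label{chain1}
Suppose that $u_\Lambda(\tau)<1$ for all isotropic $\Lambda$. Then the non-zero isotropic $\Lambda$ with $u_\Lambda(\tau)\geq0$ form a chain under inclusion. In particular, there are at most $g$ of them.
\end{prop}

{\bf Proof.} Let $\Lambda$ have rank $k\geq1$ and $u_\Lambda(\tau)\geq0$. Choose independent vectors $y_1,\ldots,y_k\in\Lambda$ that realize its successive minima. Let $\Lambda_0$ be the primitive sublattice of rank $k-1$ containing $y_1,\ldots,y_{k-1}$. It is isotropic, and $d_{\Lambda_0}\leq\mu_1\cdots\mu_{k-1}$. From (\ref{mink}) and the inequalities $u_\Lambda\geq0$, $u_{\Lambda_0}<1$ we get
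\[
\mu_k\leq\kappa\,\frac{d_\Lambda}{d_{\Lambda_0}}<\kappa\,e^{2k-T}<1.
\]
Thus $\Lambda\otimes\Q$ is spanned by lattice vectors of norm less than $1$. By (\ref{cs}), the symplectic product of two such vectors is an integer of absolute value less than $1$, so it is zero.

It follows that if $u_\Lambda(\tau)\geq0$ and $u_{\Lambda'}(\tau)\geq0$, then $\Lambda\vee\Lambda'$ is isotropic. Suppose that neither of $\Lambda,\Lambda'$ contains the other. Then $\Lambda\cap\Lambda'$, $\Lambda$, $\Lambda'$ and $\Lambda\vee\Lambda'$ have ranks $m$, $m+a$, $m+b$ and $m+a+b$ with $a,b\geq1$. By (\ref{submod}),
\[
u_{\Lambda\cap\Lambda'}+u_{\Lambda\vee\Lambda'}\geq u_\Lambda+u_{\Lambda'}+m^2+(m+a+b)^2-(m+a)^2-(m+b)^2\geq2ab\geq2.
\]
This is impossible, since both terms on the left are less than $1$. \endpf

{\bf Proof of Theorem \ref{main2}.} By Prop. \ref{morse}, it is enough to show that $Y$ is concave with defect $g$. Let $C\subset Y$ be compact. Over $\phi(C)$ the non-zero vectors of $L$ have norm at least some $\delta>0$. By (\ref{mink}), $d_\Lambda\geq\delta^k/\kappa$ there for every $\Lambda$ of rank $k$. We can therefore take $T$ so large that $u_\Lambda<0$ over $\phi(C)$ for all non-zero isotropic $\Lambda$.

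Let $\{u_\alpha\}$ be the family of the functions $u_\Lambda$ with $\Lambda\neq0$. Fix a smooth non-decreasing function $\beta:(-\infty,1)\to[0,\infty)$ that vanishes on $(-\infty,0]$ and tends to infinity at $1$. Define
\begin{equation}\label{p}
\D=\{\tau\in\Sieg_g:\ u_\alpha(\tau)<1\mbox{ for all }\alpha\},\qquad p=\sum_\alpha\beta(u_\alpha).
\end{equation}
By Prop. \ref{covol}.B, only finitely many $u_\alpha$ exceed $-1$ anywhere on a given compact set. Hence $\D$ is open, and $p$ is a smooth $\Sp(2g,\Z)$-invariant function on $\D$. On a set $\{p\leq t\}$ all the $u_\alpha$ are bounded by a common constant less than $1$. This set is therefore closed in $\Sieg_g$. It lies in $\K$, so its image in $\A_g$ is compact.

Let $\Omega\subset Y$ be the preimage under $\phi$ of the image of $\D$. Using local lifts of $\phi$, we regard $p$ as a smooth function on $\Omega$. It vanishes on $C$, and it is proper because $\phi$ is proper.

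Finally, let $x\in\Omega$ and pull back the $u_\alpha$ by a lift of $\phi$ near $x$. Put
\[
V_x=\bigcap_{u_\alpha(x)\geq0}\ker\p u_\alpha.
\]
By Prop. \ref{chain1} this subspace has codimension at most $g$. The terms of $p$ with $u_\alpha(x)<0$ vanish near $x$. So for $v\in V_x$ we have $\p p(v)=0$ and
\[
\Lev\,p(v)=\sum_\alpha\beta'(u_\alpha)\,\Lev\,u_\alpha(v)\leq0,
\]
which is (\ref{concave}). \endpf

\section{The case of curves}

The moduli space of curves is not proper over $\A_g$, because a curve can acquire a separating node while its Jacobian tends to a product. We therefore need a second family of barriers, placed along the locus of products. We show that at most $g-1$ of the new functions are active at any point.

Let $\A_g^\ind\subset\A_g$ be the open set of principally polarized Abelian varieties that are not products. The period map is proper on the moduli space of stable curves of compact type (see, for example, \cite{Hain}). Such a curve is smooth if and only if its Jacobian is not a product. Hence the period map $\M_g\to\A_g^\ind$ is proper.

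{\noindent\bf Definition.} Let $\lambda$ be the determinant of the Hodge bundle. A {\it modular form of weight $k$} on $\T_g$ is a holomorphic section of $\lambda^k$ that is invariant under some subgroup of finite index in $\Mod_g$.

\begin{theo}\label{main3}
Let $g\geq3$.

\noindent{\bf A.} Let $Y$ be a connected $n$-dimensional complex manifold with a proper period map $\phi:Y\to\A_g^\ind$. Let $Z$ be the zero set of any holomorphic section of a positive vector bundle of rank $c\geq1$ on $Y$. Then the pair $(Y,Z)$ is $(n-2g+1-c)$-connected.

\noindent{\bf B.} For $1\leq c\leq g-2$, the common zero set in $\T_g$ of any $c$ modular forms of positive weight is $(g-3-c)$-connected.

\noindent{\bf C.} For each $c$ with $1\leq c\leq g-2$, there are $c$ modular forms of positive weight whose common zero set in $\T_g$ has non-zero reduced homology in degree $g-2-c$.
\end{theo}

{\bf Remark.} The loss of $2g-1$ in part A cannot be reduced either. The hyperelliptic locus in the moduli space $\M_g[3]$ of curves with level $3$ structure is closed, smooth and affine of dimension $2g-1$. The trivial line bundle on it is positive, and the section $1$ has no zeros.

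{\bf Remark.} Theorems \ref{main2} and \ref{main3} show that $\M_g$, the universal curve and $\A_g$ behave like projective manifolds of dimensions $g-2$, $g-1$ and $g(g-1)/2$, respectively. These numbers are also the top degrees of their tautological rings.

\bigskip

{\bf Example: divisors in $\M_g$.} Let $D\subset\M_g$ be a non-empty divisor, possibly reducible, where $g\geq3$. The group ${\rm Pic}(\M_g)\otimes\Q$ is spanned by $\lambda$ \cite{AC}, so a positive multiple of $D$ is the divisor of a $\Mod_g$-invariant modular form of some weight $k$. The boundary of the Satake compactification of $\M_g$ has codimension two. Hence some compact curve in $\M_g$ meets $D$ without lying in it, and therefore $k>0$. Part B now applies to any $c$ divisors. Since $\T_g$ is contractible, we obtain the following statement, in which $\M_g$ and its subvarieties are regarded as orbifolds.

\begin{cor}\label{div}
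Let $g\geq3$, and let $Z$ be the intersection of any $c$ non-empty divisors in $\M_g$. Then the maps
\[
\pi_i^{\rm orb}(Z)\to\pi_i^{\rm orb}(\M_g),\qquad H_i(Z,\Q)\to H_i(\M_g,\Q)
\]
are bijective for $i<g-2-c$ and surjective for $i=g-2-c$. In particular, any $g-2$ divisors have a common point, and any $g-3$ divisors have connected intersection. For every divisor $D$, the map $\pi_1^{\rm orb}(D)\to\Mod_g$ is surjective if $g\geq4$ and bijective if $g\geq5$.
\end{cor}

This proves (\ref{intro2}). If $g\geq4$ and the preimage of $D$ in $\T_g$ is locally irreducible, then that preimage is irreducible, because it is connected. In this case every non-empty Zariski open subset of $D$ has the full mapping class group as its monodromy group.

\bigskip

The new barriers are again made from covolumes.

{\noindent\bf Definition.} A {\it splitting} is an unordered decomposition $\Pi=\{L_1,\ldots,L_k\}$ of $L$ into a direct sum of $k\geq2$ non-zero sublattices that are mutually orthogonal for the symplectic form. We write $|\Pi|=k$. A splitting {\it refines} $\Pi$ if each of its summands lies in one of the $L_i$.

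The summands of a splitting are unimodular symplectic lattices, so $|\Pi|\leq g$. By the Wirtinger inequality, $d_{L_i}(\tau)\geq1$, with equality if and only if $L_i\otimes\R$ is $J_\tau$-invariant. Hence the function
\begin{equation}\label{F}
F_\Pi=\sum_{i=1}^k\log d_{L_i}
\end{equation}
is non-negative, and it vanishes exactly at those $\tau$ whose Abelian variety is a product according to $\Pi$. By Prop. \ref{covol}.A it is plurisubharmonic. Since each term of (\ref{F}) is non-negative, Prop. \ref{covol}.B shows that on a given compact subset of $\Sieg_g$ only finitely many $F_\Pi$ take a value below a given constant. We refer to this as {\it local finiteness}.

\begin{prop}\label{refine}
Fix $T$, and hence the set $\K$. For every $\e>0$ there is a number $\eta(\e)>0$ with the following property. If $\tau\in\K$ and $F_\Pi(\tau),F_{\Pi'}(\tau)\leq\eta(\e)$, then $\Pi$ and $\Pi'$ have a common refinement $\Pi''$ with $F_{\Pi''}(\tau)<\e$.
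\end{prop}

{\bf Proof.} Suppose first that $F_\Pi(\tau)=F_{\Pi'}(\tau)=0$. Both splittings are then orthogonal for the Euclidean metric $(\ ,\ )_\tau$, and we can use Kneser's argument \cite{Kneser}. Call a non-zero vector of $L$ irreducible if it is not the sum of two non-zero vectors of $L$ that are orthogonal in this metric. By induction on the norm, the irreducible vectors generate $L$. Each of them lies in one summand $L_i$ of $\Pi$ and in one summand $L'_j$ of $\Pi'$. Hence $L$ is the direct sum of the lattices $L_i\cap L'_j$. The non-zero ones are mutually orthogonal for the symplectic form, and their real spans are $J_\tau$-invariant. They form a common refinement $\Pi''$ with $F_{\Pi''}(\tau)=0$.

Now suppose that the proposition fails for some $\e$. Then there are counterexamples $(\tau_m,\Pi_m,\Pi'_m)$ with $F_{\Pi_m}(\tau_m)\to0$ and $F_{\Pi'_m}(\tau_m)\to0$. The set $\K$ has compact image in $\A_g$. After applying elements of $\Sp(2g,\Z)$ and passing to a subsequence, we may therefore assume that $\tau_m$ converges to a point $\tau$. By local finiteness we may also assume that $\Pi_m=\Pi$ and $\Pi'_m=\Pi'$ do not depend on $m$. Then $F_\Pi(\tau)=F_{\Pi'}(\tau)=0$. The common refinement found above satisfies $F_{\Pi''}(\tau_m)\to0$, which is a contradiction. \endpf

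Given a number $\e_{g+1}>0$, define $\e_g,\e_{g-1},\ldots,\e_2$ and the new barrier functions by
\begin{equation}\label{uPi}
\e_k=\min\Big\{\e_{k+1},\ \tfrac12\,\eta(\e_{k+1})\Big\},\qquad u_\Pi=2-\frac{F_\Pi}{\e_{|\Pi|}}.
\end{equation}
Again $\Lev\,u_\Pi\leq0$, and $\Sp(2g,\Z)$ permutes these functions.

\begin{prop}\label{chain2}
Suppose that $\tau\in\K$ and that $u_\Pi(\tau)<1$ for all splittings $\Pi$. Then the splittings with $u_\Pi(\tau)\geq0$ form a chain under refinement. In particular, there are at most $g-1$ of them.
\end{prop}

{\bf Proof.} Suppose that $u_\Pi(\tau)\geq0$ and $u_{\Pi'}(\tau)\geq0$, and that neither splitting refines the other. Put $k=\max\{|\Pi|,|\Pi'|\}$. Then $F_\Pi(\tau)$ and $F_{\Pi'}(\tau)$ are at most $2\e_k\leq\eta(\e_{k+1})$. By Prop. \ref{refine} there is a common refinement $\Pi''$ with $F_{\Pi''}(\tau)<\e_{k+1}$. It differs from both $\Pi$ and $\Pi'$, so $|\Pi''|\geq k+1$. Hence $F_{\Pi''}(\tau)<\e_{|\Pi''|}$, which means that $u_{\Pi''}(\tau)>1$, a contradiction. The members of a chain have distinct values of $|\Pi|$, and these lie between $2$ and $g$. \endpf

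{\bf Proof of Theorem \ref{main3}.} To prove part A we show that $Y$ is concave with defect $2g-1$. Let $C\subset Y$ be compact, and choose $T$ as in the proof of Th. \ref{main2}. The compact set $\phi(C)$ contains no products. By local finiteness there is a number $\e_{g+1}>0$ such that $F_\Pi>2\e_{g+1}$ over $\phi(C)$ for every splitting $\Pi$. With this choice in (\ref{uPi}), all the $u_\Pi$ are negative over $\phi(C)$.

Now let $\{u_\alpha\}$ consist of all the $u_\Lambda$ with $\Lambda\neq0$ together with all the $u_\Pi$. The closed invariant set
\begin{equation}\label{closure}
\{\tau\in\Sieg_g:\ u_\alpha(\tau)\leq1\mbox{ for all }\alpha\}
\end{equation}
lies in $\K$, and $F_\Pi\geq\e_2$ on it for every $\Pi$. Its image is therefore a compact subset of $\A_g^\ind$. Define $\D$ and $p$ by (\ref{p}) for the enlarged family, and define $\Omega$ and $V_x$ as before. Exactly as in the proof of Th. \ref{main2}, the function $p$ is smooth and proper on $\Omega$, vanishes on $C$, and satisfies (\ref{concave}). By Props. \ref{chain1} and \ref{chain2}, at most $g+(g-1)$ of the $u_\alpha$ are non-negative at any point of $\D$. So $V_x$ has codimension at most $2g-1$, and part A follows from Prop. \ref{morse}.

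For part B, choose a subgroup $G$ of finite index in the level $3$ subgroup of $\Mod_g$ that fixes all the forms $f_1,\ldots,f_c$. Then $Y=G\backslash\T_g$ is a finite unramified cover of $\M_g[3]$, and its period map to $\A_g^\ind$ is proper. The bundle $\lambda$ is ample on $\M_g[3]$, being the pullback of an ample bundle on $\A_g[3]$ by a quasi-finite map. A projective embedding by a power of $\lambda$ gives it a metric of positive curvature, which we pull back to $Y$. Thus $(f_1,\ldots,f_c)$ is a section of a direct sum of $c$ positive line bundles. By part A with $n=3g-3$, the pair formed by $Y$ and the zero set is $(g-2-c)$-connected. Since $\T_g$ is contractible, part B follows.

For part C we use a theorem of Schneider \cite[Theorem 1.2]{Schneider}: each component $H$ of the hyperelliptic locus in $\M_g[2]$ is a connected component of the intersection of $g-2$ thetanull divisors. Let $t_1,\ldots,t_{g-2}$ be the eighth powers of the corresponding theta constants. They are modular forms of weight $4$. For $1\leq c\leq g-2$ set
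\[
Z_c=\{t_1=\cdots=t_{c-1}=0,\ \ t_ct_{c+1}\cdots t_{g-2}=0\}\subset\T_g.
\]
We prove that $\widetilde H_{g-2-c}(Z_c,\Z)\neq0$ by downward induction on $c$.

The preimage of $H$ in $\T_g$ is open and closed in $Z_{g-2}$. It is a locally finite union of fixed point sets of hyperelliptic involutions, and these sets are disjoint because a curve has at most one such involution. There are infinitely many of them, since for $g\geq3$ the centralizer of a hyperelliptic involution has infinite index in $\Mod_g$. So $Z_{g-2}$ is disconnected, which is the case $c=g-2$.

For $c\leq g-3$ write $Z_c=A\cup B$, where
\[
A=\{t_1=\cdots=t_c=0\},\qquad B=\{t_1=\cdots=t_{c-1}=0,\ \ t_{c+1}\cdots t_{g-2}=0\}.
\]
Then $A\cap B=Z_{c+1}$. Each of $A$ and $B$ is defined by $c$ forms, so by part B its reduced homology vanishes in degree $g-3-c$. These analytic sets can be triangulated simultaneously, and the Mayer--Vietoris sequence gives a surjection
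\[
\widetilde H_{g-2-c}(Z_c,\Z)\longrightarrow\widetilde H_{g-3-c}(Z_{c+1},\Z).
\]
The group on the right is non-zero by induction. This proves part C. \endpf

\bigskip

The same barriers also give information on singular subvarieties.

\begin{theo}\label{sub}
Let $g\geq3$, and let $W\subset\M_g$ be a closed irreducible subvariety of dimension at least $2g$. Then $W$ meets every non-empty divisor in $\M_g$, and $W$ is not Stein. Consequently the maximal dimension of a closed affine subvariety of $\M_g$ is $2g-1$.
\end{theo}

{\bf Proof.} Replace $W$ by a component of its preimage in $Y=\M_g[3]$. It is enough to show that $W$ carries no function $\psi$ that is locally the restriction of a smooth strictly plurisubharmonic function on $Y$. Indeed, a Stein space carries such a function. So does a subvariety that misses the zero set of a form $f$ of positive weight, namely $\psi=-\log\|f\|^2$.

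Suppose that $\psi$ exists. Construct $\Omega$ and $p$ as in the proof of Th. \ref{main3}.A, taking for $C$ a point of $W$. The set $\Omega$ is relatively compact in $Y$, because (\ref{closure}) has compact image in $\A_g^\ind$. So $\psi$ is bounded on $W\cap\Omega$. Since $p$ is proper, $p-\psi$ attains its minimum over $W\cap\Omega$ at some point $x$.

Take local coordinates $z$ on $Y$ centered at $x$. For each of the at most $2g-1$ functions with $u_\alpha(x)\geq0$, write
\[
u_\alpha(z)=u_\alpha(x)+{\rm Re}\,P_\alpha(z)+\Lev\,u_\alpha(z)+O(|z|^3),
\]
where $P_\alpha$ is a holomorphic polynomial with $P_\alpha(0)=0$. The common zero set of the $P_\alpha$ on $W$ has positive dimension at $x$. It therefore contains a holomorphic disc $\gamma(t)$ with $\gamma(0)=x$, such that $|\gamma(t)|$ is comparable to $|t|^m$ for some $m\geq1$. Since $\Lev\,u_\alpha\leq0$ and $\beta$ is smooth and non-decreasing,
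\[
p(\gamma(t))\leq p(x)+O(|t|^{3m}).
\]
On the other hand, the same Taylor expansion for $\psi$ shows that the mean of $\psi(\gamma(t))$ over a small circle $|t|=\rho$ is at least $\psi(x)+a\rho^{2m}$, for some $a>0$. For small $\rho$ the mean of $p-\psi$ over this circle is then less than its value at $x$. This contradicts the choice of $x$.

The hyperelliptic locus is closed and affine of dimension $2g-1$, which gives the last assertion. \endpf

\end{document}
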